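\documentclass{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\vn}[1]{\lVert#1\rVert}
\newcommand{\IP}[2]{\left<#1,#2\right>}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Surface diffusion flow near spheres in every dimension]
{Surface diffusion flow near spheres in every dimension, and a singularity below $8\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the surface diffusion flow of closed immersed hypersurfaces of any dimension $n\ge2$.
First we show that if the initial image is close to a sphere or a hyperplane at every point and
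scale, then the flow is embedded, is immortal, and converges exponentially to a round sphere. We
deduce the same conclusion when the tracefree curvature is small in $L^n$. For surfaces we prove
that $\int|A^o|^2d\mu<\pi/3$ suffices. Finally we show that the threshold $8\pi$ of the Willmore
flow fails for surface diffusion: there is an embedded sphere with $\int|A^o|^2d\mu<8\pi$ whose
flow pinches off a catenoidal neck in finite time. This flow stays embedded and its tracefree
curvature stays bounded in $L^2$, which disproves a recent conjecture of Wheeler.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n$ be a closed connected manifold, $n\ge2$. A smooth family of immersions
$f:M\times[0,T)\to\R^{n+1}$, with images $M_t=f_t(M)$, moves by surface diffusion if
\begin{equation}\label{SD}
\partial_tf=(\Delta H)\nu .
\end{equation}
Here $\nu$ is a unit normal and $H$ is the trace of the second fundamental form $A$, so that $H=n$
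on the unit sphere with its outer normal. We write $A^o$ for the tracefree part of $A$. Every smooth
initial immersion generates a unique maximal solution, which depends continuously on the data
\cite{EMS}, and $T$ always denotes the maximal time. The signed enclosed volume and the area satisfy
\begin{equation}\label{volarea}
\ddt\Vol M_t=0,\qquad \ddt|M_t|=-\int_M|\nabla H|^2d\mu .
\end{equation}

Wheeler \cite{W12} proved that for $n=2$ there is an $\epsilon_0>0$ such that every flow with
$\int|A^o|^2d\mu\le\epsilon_0$ at $t=0$ is embedded, is immortal, and converges exponentially to a
round sphere. The constant is not computed there, and the proof is tied to dimension two. Our main
result addresses both points.

\begin{thm}\label{main}
For every $n\ge2$ there is an $\epsilon_0=\epsilon_0(n)>0$ with the following property. If
$f:M^n\times[0,T)\to\R^{n+1}$ solves \eqref{SD} and
\begin{equation}\label{small}
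\int_M|A^o|^nd\mu\bigg|_{t=0}<\epsilon_0,
\end{equation}
then $T=\infty$, every $f_t$ is an embedding, and $M_t$ converges smoothly and exponentially fast to
a round sphere. For $n=2$ one may take $\epsilon_0=\pi/3$.
\end{thm}

The exponent in \eqref{small} is the scale invariant one, and nothing is assumed about the area or
the mean curvature. In fact no curvature hypothesis is needed. Call a compact set
$\Sigma\subset\R^{n+1}$ \emph{$\epsilon$-round} if for every $x\in\Sigma$ and $r>0$ the set
$\Sigma\cap B_r(x)$ lies within distance $\epsilon r$ of some round $n$-sphere or hyperplane.

\begin{thm}\label{round}
For every $n\ge2$ there is an $\epsilon_1=\epsilon_1(n)>0$ such that the conclusions of Theorem
\ref{main} hold whenever $f_0(M)$ is $\epsilon_1$-round.
\end{thm}

This covers, for instance, all smooth radial graphs over the unit sphere with small Lipschitz norm.
Their tracefree curvature can be arbitrarily large in $L^n$.

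It is then natural to ask for the best constant when $n=2$. The obvious candidate is $8\pi$. Below
this value surfaces are embedded, by Li \& Yau \cite{LY}, and it is the sharp threshold for the
Willmore flow of spheres, by Kuwert \& Sch\"atzle \cite{KS04} and Blatt \cite{Bl}. For surface
diffusion it is too large.

\begin{thm}\label{sing}
There is a solution $f:S^2\times[0,T)\to\R^3$ of \eqref{SD}, consisting of dumbbells of revolution,
such that
\[
\int_{S^2}|A^o|^2d\mu\bigg|_{t=0}<8\pi\qquad\text{and}\qquad T<\infty .
\]
For every $t<T$ the map $f_t$ is an embedding, $\int|A^o|^2d\mu\le9\pi$, and the radius of the waist
satisfies $m(t)\le(T-t)^{1/2}$. As $t\nearrow T$ the surfaces $m(t)^{-1}M_t$ converge locally in
$C^2$ to a catenoid.
\end{thm}

The optimal constant $\epsilon_*$ in Wheeler's theorem therefore satisfies
\[
\pi/3\le\epsilon_*<8\pi .
\]
We do not determine its value, and our constants for $n\ge3$ are not explicit.

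The flow \eqref{SD} goes back to Mullins \cite{Mu}. Escher, Mayer and Simonett \cite{EMS} proved
that spheres of any dimension are stable under small $C^{2,\alpha}$ perturbations, and we use their
theorem in the last step of our argument. LeCrone and Simonett \cite{LS} weakened the norm to
$C^{1,\alpha}$, and Koch and Lamm \cite{KL} treated entire graphs with small Lipschitz constant. The
integral method of \cite{W12} comes from Kuwert \& Sch\"atzle \cite{KS01,KS02}. It has recently been
carried over to polyharmonic flows of surfaces \cite{MPWW}.

The first finite time singularities for closed surfaces were constructed this year by Wheeler
\cite{W26}, from a self-similar conical profile whose existence is verified by interval arithmetic.
In those examples the waist is comparable to $(T-t)^{1/4}$ and $\int|A^o|^2d\mu$ diverges. It is
conjectured in \cite[Section 1.1]{W26} that this integral diverges near every finite time
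singularity of a flow which remains embedded. Theorem \ref{sing} is a counterexample. Its
singularity is of Type II, and the proof uses no computer.

Several of our tools are borrowed. Smoothing from a flatness condition at all scales was established
for mean curvature flow by Hershkovits \cite{He}, and the scale invariant treatment of the graph
equation is in the spirit of \cite{KL}. Shiohama and Xu \cite{SX} related $\vn{A^o}_n$ to Morse
theory through the integral formula of Chern and Lashof \cite{CL}; we combine this idea with the
conformal volume of \cite{LY}. The constant $\pi/3$ rests on Brendle's logarithmic Sobolev
inequality \cite{Br}. In Theorem \ref{sing} we remove one unstable mode by a shooting argument of
Wa\.zewski type, as is customary in Type II constructions such as \cite{Sc}.

The plan is as follows. Section 2 contains interior estimates and a lifespan theorem which requires
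only flatness of the initial image. In Section 3 we show that \eqref{small} implies roundness, and
that for surfaces $\int|A^o|^2d\mu$ decreases when it is below $\pi/3$. Theorems \ref{main} and
\ref{round} are proved in Section 4. Section 5, which can be read independently, proves Theorem
\ref{sing}.

\section{Local estimates}

In this section we first record interior estimates. We then use them to bound the lifespan from
below and to control self-intersections. Constants $c$ depend only on $n$ and on the order of
differentiation. Set
\[
\kappa(t)=\max_{0\le k\le3}\vn{\nabla_{(k)}A}_\infty^{1/(k+1)},\qquad
\Theta(t)=\max_{0\le k\le3}t^{(k+1)/4}\vn{\nabla_{(k)}A}_\infty .
\]
For the graph of a function $u$, equation \eqref{SD} takes the form
\begin{equation}\label{graph}
\partial_tu+g^{ij}g^{kl}D_{ijkl}u=b_1(Du)*D^2u*D^3u+b_2(Du)*D^2u*D^2u*D^2u,
\end{equation}
where $g_{ij}=\delta_{ij}+D_iuD_ju$ and $b_1,b_2$ are smooth. The equation is odd in $u$, so
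$b_1(0)=0$.

\begin{lem}[Interior estimates]\label{interior}
If $f$ solves \eqref{SD} on $[-1,0]$ with $\kappa\le1$, then $\vn{\nabla_{(k)}A}_\infty\le c(n,k)$
on $[-\frac12,0]$ for all $k$. In particular, $\kappa$ is unbounded on $[0,T)$ if $T<\infty$.
\end{lem}

\begin{proof}
The time derivatives of $f$, $g$ and $\nu$ are bounded. Hence, in a backward parabolic cylinder of
definite size, a neighbourhood in $M$ of any point is the graph of a solution of \eqref{graph} with
$\partial_tu$ and $D^ku$, $k\le5$, bounded. By interpolation $Du$, $D^2u$ and $D^3u$ are H\"older
continuous in space and time. The interior Schauder estimates, applied to \eqref{graph} and its
derivatives, give the bounds. If $T<\infty$ and $\kappa$ is bounded, they show that $f_t$ converges
smoothly to an immersion as $t\nearrow T$, and the flow can be continued.
\end{proof}

We use these bounds together with the usual compactness theorem: pointed immersions or flows with
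bounds on all derivatives of curvature subconverge, smoothly on intrinsic balls, to complete
connected ones. No area bound is needed for this.

Call a set $\Sigma$ \emph{$(\beta,\rho)$-flat} if for every $x\in\Sigma$ and $r\le\rho$ the set
$\Sigma\cap B_r(x)$ lies within distance $\beta r$ of a hyperplane.

\begin{thm}[Lifespan Theorem]\label{life}
For every $\delta\in(0,1)$ there is a $\beta\in(0,\delta)$, depending only on $n$ and $\delta$, such
that if $f_0(M)$ is $(\beta,\rho)$-flat then $T>(\beta\rho)^4$, and for $t\le(\beta\rho)^4$
\begin{equation}\label{displ}
\Theta(t)\le\delta,\qquad |f_t-f_0|\le c\delta t^{1/4}.
\end{equation}
\end{thm}

\begin{proof}
The second estimate follows from the first by integrating \eqref{SD}. We may assume that $\delta$ is
small. If the theorem fails, then by Lemma \ref{interior} there are flows $f_j$ with
$(\beta_j,\rho_j)$-flat initial images, $\beta_j\to0$, for which $\Theta$ first reaches $\delta$ at
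a time $t_j\le(\beta_j\rho_j)^4$, say at the point $p_j$. Rescale so that $t_j=1$; then
$\rho_j\ge1/\beta_j$. After a rigid motion $f_j(p_j,0)=0$, and the part of the initial image in the
ball of radius $\beta_j^{-1/2}$ about $0$ lies within $2\beta_j^{1/2}$ of $\{x_{n+1}=0\}$.

A subsequence converges to a flow of complete connected hypersurfaces on $(0,1]$ with
\[
\Theta\le\delta,\qquad\Theta(1)=\delta,\qquad|x_{n+1}|\le c\delta t^{1/4}.
\]
Interpolation along geodesics gives
$|\nabla x_{n+1}|^2\le4\vn{x_{n+1}}_\infty\vn{A}_\infty\le c\delta^2$. So the projection to $\R^n$
is a covering map, and the limit is an entire graph with $|D^ku|\le c\delta t^{(1-k)/4}$ for
$0\le k\le5$. By \eqref{graph},
\[
|\partial_tu+\Delta_{\R^n}^2u|\le c\delta^3t^{-3/4}.
\]
The $L^1$ norm of the biharmonic heat kernel is finite and independent of time, and $u\to0$
uniformly as $t\searrow0$. Duhamel's formula therefore gives $|u(\cdot,1)|\le c\delta^3$. Lemma
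\ref{interior} gives $|D^{15}u(\cdot,1)|\le c$. Interpolating, $|D^ku(\cdot,1)|\le c\delta^2$ for
$k\le5$. Thus $\delta=\Theta(1)\le c\delta^2$, which is false for small $\delta$.
\end{proof}

In this regime embeddedness propagates backwards in time. With $d_t$ the intrinsic distance, let
\[
\omega(t)=\inf_{p\ne q}\frac{|f_t(p)-f_t(q)|}{\min\{d_t(p,q),t^{1/4}\}} .
\]

\begin{lem}\label{emb}
In Theorem \ref{life} let $\delta$ be sufficiently small, and put $t_0=(\beta\rho)^4$. If
$\omega(t_0)>\frac12$, then $f_t$ is an embedding for all $t\in[0,t_0]$.
\end{lem}

\begin{proof}
Suppose $\omega(t)=\frac12$ for some $t\in(0,t_0]$, and rescale so that $t=1$. Choose $p,q$ for
which the quotient is below $\frac34$. Since $|A|\le\delta$, we must have $d_t(p,q)\ge10$ and
$|f_t(p)-f_t(q)|<1$. By flatness and \eqref{displ}, $M_t\cap B_5(f_t(p))$ lies within $c\delta$ of a
hyperplane. The geodesic ball of radius $3$ about $q$ is a graph of slope at most $c\delta$ over
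this hyperplane. It therefore contains a point $q'$ with $|f_t(q')-f_t(p)|\le c\delta$. As
$d_t(p,q')\ge7$, we obtain $\omega(t)\le c\delta$, a contradiction.

By continuity $\omega>\frac12$ on $(0,t_0]$, so $f_t$ is injective for these times. A double point
of $f_0$ would give $\omega(t)=O(t^{3/4})$, so $f_0$ is injective too.
\end{proof}

\section{Integral estimates}

This section has two parts. The first concerns a fixed immersion in any dimension, and the second
concerns the flow of surfaces. We write $E=\int_M|A^o|^nd\mu$. This quantity is unchanged by
M\"obius transformations and by stereographic projection.

\begin{lem}\label{confvol}
Every immersion $F:M^n\to S^{n+1}$, with mean curvature $H$ in $S^{n+1}$, satisfies
\[
\Big(\int_M\big(1+H^2/n^2\big)^{n/2}d\mu\Big)^{1/n}\le|S^n|^{1/n}+cE^{1/n}.
\]
\end{lem}

\begin{proof}
The unit normals of $F$ in $\R^{n+2}$ are $\xi=F\cos\varphi+\nu\sin\varphi$. At the foot of such a
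normal the height function $-\IP{F}{\xi}$ is critical, with Hessian
\[
A_\xi=\alpha g+A^o\sin\varphi,\qquad\alpha=\cos\varphi+\tfrac Hn\sin\varphi .
\]
By the area formula, the integral of $|\det A_\xi|$ over the normals of index $k$ is
$\int_{S^{n+1}}\mu_k(\xi)d\xi$, where $\mu_k(\xi)$ counts the critical points of index $k$. Since
$M$ is connected, the Morse inequalities give $\mu_0\le1+\mu_1$ for almost every $\xi$.

A form of index one is indefinite, as $n\ge2$. For such a normal $|\alpha|\le|A^o|$, and so
$|\det A_\xi|\le2^n|A^o|^n$. If instead $\alpha>|A^o|$, the index is zero and
$\det A_\xi\ge(\alpha-|A^o|)^n$. Hence
\[
\int_M\int_0^{2\pi}(\alpha-|A^o|)_+^n\,d\varphi\,d\mu\le|S^{n+1}|+cE .
\]
We conclude using the triangle inequality in $L^n$ and the identity
\[
\int_0^{2\pi}\alpha_+^nd\varphi=\big(1+H^2/n^2\big)^{n/2}\,\frac{|S^{n+1}|}{|S^n|}.\qedhere
\]
\end{proof}

\begin{prop}\label{static}
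For every $\epsilon>0$ there is an $\epsilon'=\epsilon'(n,\epsilon)>0$ such that the image of any
immersion $M^n\to\R^{n+1}$ with $E<\epsilon'$ is $\epsilon$-round.
\end{prop}

\begin{proof}
Argue by contradiction, normalise the offending balls to $B_1(0)$, and pass to $S^{n+1}$. It then
suffices to show the following: if $E_j\to0$ and the images converge in the Hausdorff distance to
$X\subset S^{n+1}$, then $X$ lies in a round $n$-sphere.

By Lemma \ref{confvol},
\begin{equation}\label{mob}
\text{every M\"obius image of the $j$-th immersion has area at most }|S^n|+o(1).
\end{equation}
Dilating about a double point would produce area at least $2|S^n|$ in the limit. So for large $j$
the immersions are embeddings. By continuity each has a M\"obius image $\Sigma_j$ which bisects the
volume of $S^{n+1}$. The isoperimetric inequality gives $|\Sigma_j|\ge|S^n|$. Since
$(1+x^2)^{n/2}\ge1+|x|^n$, Lemma \ref{confvol} yields
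\begin{equation}\label{balanced}
|\Sigma_j|\to|S^n|,\qquad\int_{\Sigma_j}|H|^nd\mu\to0 .
\end{equation}
For $x\in\Sigma_j$ let $v(r)=|\Sigma_j\cap B_r(x)|$. The Michael--Simon inequality \cite{MS} in
$\R^{n+2}$ gives $v^{1-1/n}\le c(v'+\vn{H}_nv^{1-1/n}+v)$ for almost every $r$. Absorbing and
integrating, we find for large $j$
\begin{equation}\label{density}
|\Sigma_j\cap B_r(x)|\ge c^{-1}r^n\qquad(x\in\Sigma_j,\ r\le1).
\end{equation}

Up to rotations, the original hypersurface is $\lambda_j\Sigma_j$ in stereographic coordinates $y$,
for some $\lambda_j\ge1$. We pass to a subsequence along which the rotations converge and
$\lambda_j$ converges in $[1,\infty]$.

Suppose $\lambda_j$ is bounded. The regions bounded by $\Sigma_j$ subconverge in $L^1$ to an
isoperimetric region, which is a hemisphere. By \eqref{balanced} the perimeters converge, so the
area measures converge to that of the equator. By \eqref{density} the Hausdorff limit of $\Sigma_j$
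lies in the equator, and the claim follows.

Suppose $\lambda_j\to\infty$. On compact subsets of $\R^{n+1}$ the hypersurfaces $\lambda_j\Sigma_j$
have bounded area, by \eqref{mob}. On $\{|y|\le1\}$ the Euclidean mean curvature of $\Sigma_j$ is at
most $c(|H|+1)$. So by \eqref{balanced} that of $\lambda_j\Sigma_j$ tends to zero locally in $L^n$.
By Allard's compactness theorem \cite{Al} a subsequence converges to a stationary integral varifold
with weight $\mu$. By \eqref{density} its support contains $X\setminus\{\infty\}$. If $x$ is in the
support, \eqref{mob} gives
\[
\int\Big(\frac2{1+|y-x|^2}\Big)^nd\mu(y)\le|S^n| .
\]
A hyperplane through $x$ gives equality here. By the monotonicity formula $\mu(B_r(x))$ is at least
the area of a flat disc of radius $r$, so the two must agree for every $r$. The varifold is
therefore a cone of density one, that is, a hyperplane.
\end{proof}

We now turn to surfaces. The explicit constant comes from the following multiplicative inequality
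for the operator $\cP=-\Delta+\frac12H^2$.

\begin{lem}\label{agmon}
Every smooth tensor $\Xi$ on a closed immersed surface in $\R^3$ satisfies
\[
\vn{\Xi}_\infty^2\le\frac1\pi\vn{\Xi}_2\vn{\cP\Xi}_2 .
\]
\end{lem}

\begin{proof}
After scaling, Brendle's inequality \cite{Br} states that for $\tau>0$ and $v>0$ with $\vn{v}_2=1$,
\[
\int_Mv^2\log v^2d\mu+2+\log(4\pi\tau)\le\tau\int_M\big(4|\nabla v|^2+H^2v^2\big)d\mu .
\]
We convert this to a heat kernel bound by Davies' method, as in \cite{BCL}. Let $u>0$ solve
$\partial_su=-\cP u$ on $[0,t]$. Put $p=t/(t-s)$, $v=u^{p/2}/\vn{u^{p/2}}_2$ and
$\tau=s(t-s)/t\le t/4$. Then
\begin{align*}
\frac d{ds}\log\vn{u}_p
&=\frac1t\int_Mv^2\log v^2d\mu-\int_M\Big(\frac{4\tau}t|\nabla v|^2+\frac12H^2v^2\Big)d\mu\\
&\le-\frac{2+\log(4\pi\tau)}t .
\end{align*}
Integration over $(0,t)$ gives $\vn{e^{-t\cP}}_{L^1\to L^\infty}\le(4\pi t)^{-1}$. By Kato's
inequality the same bound holds on tensors. So for $s>0$ the operator
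$(\cP+s)^{-2}=\int_0^\infty te^{-st}e^{-t\cP}dt$ maps $L^1$ to $L^\infty$ with norm at most
$(4\pi s)^{-1}$. By self-adjointness,
$\vn{\Xi}_\infty^2\le(4\pi s)^{-1}\vn{(\cP+s)\Xi}_2^2$. Now take $s=\vn{\cP\Xi}_2/\vn{\Xi}_2$.
\end{proof}

\begin{prop}\label{mono}
If $n=2$ and $E(0)<\pi/3$, then $E$ is nonincreasing along the flow and
$\int_0^T\vn{A^o}_\infty^4dt<\infty$.
\end{prop}

\begin{proof}
Consider a time at which $x=E/\pi<\frac13$. Put $B=\vn{\cP A^o}_2$ and
\[
G=\int_M\big(|\nabla A^o|^2+\tfrac12H^2|A^o|^2\big)d\mu=\int_M\IP{\cP A^o}{A^o}d\mu\le\sqrt E\,B .
\]
We may assume $B>0$, since otherwise the surface is a round sphere. Define $y\ge0$ by
$y^2B^2=\vn{A^o}_\infty^2\vn{A^o}_4^4$. Lemma \ref{agmon} shows that
\[
\vn{A^o}_\infty^2G\le xB^2,\qquad\vn{A^o}_6^3\le yB,\qquad y\le x .
\]
Simons' identity and the Codazzi equations give
\[
\cP A^o=-(\nabla_{(2)}H)^o+|A^o|^2A^o,\qquad G=\tfrac12\vn{\nabla H}_2^2+\vn{A^o}_4^4 .
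\]
The Gauss curvature is at least $-\frac12|A^o|^2$. Hence, by Bochner's formula,
\begin{align*}
\tfrac12\vn{\Delta H}_2^2
&\ge\vn{(\nabla_{(2)}H)^o}_2^2-\tfrac12\vn{A^o}_\infty^2\vn{\nabla H}_2^2\\
&\ge\big((1-y)^2-x+y^2\big)B^2 .
\end{align*}
The Codazzi equations also imply $|\nabla A^o|^2\ge\frac14|\nabla H|^2$. Therefore
$\int H^2|A^o|^2d\mu\le G+\vn{A^o}_4^4$, and so $\int H^2|A^o|^4d\mu\le(x+y^2)B^2$. Combining these,
\begin{align*}
\ddt E&=-\int_M\big(\Delta H+H|A^o|^2\big)\Delta H\,d\mu
\le-\tfrac12\vn{\Delta H}_2^2+\tfrac12\int_MH^2|A^o|^4d\mu\\
&\le-\big(1-2y+\tfrac32y^2-\tfrac32x\big)B^2\le-(1-3x)\big(1-\tfrac x2\big)B^2 .
\end{align*}
The last step uses $y\le x<\frac13$. Thus $E$ is nonincreasing and $\int_0^TB^2dt<\infty$. Finally
$\vn{A^o}_\infty^4\le EB^2/\pi^2$ by Lemma \ref{agmon}.
\end{proof}

\section{Asymptotic behaviour}

We can now prove the two convergence theorems. We use the result of \cite{EMS} in the following
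form. A flow which starts from a normal graph over a round sphere, with sufficiently small $C^3$
norm, is immortal, remains a normal graph, and converges smoothly and exponentially fast to a round
sphere.

\begin{lem}\label{flat}
For every $\beta>0$ there are $\epsilon,\rho\in(0,1)$ such that every connected $\epsilon$-round set
$\Sigma$ of diameter $2$ is $(\beta,\rho)$-flat.
\end{lem}

\begin{proof}
Let $K$ be large, $\rho=K^{-1}$ and $\epsilon=K^{-2}$. For $x\in\Sigma$ and $r\le\rho$, the set
$\Sigma\cap B_{Kr}(x)$ lies within $r/K$ of a sphere or hyperplane $S$. If $S$ had radius at most
$Kr/4$, this set would lie in $B_{3Kr/4}(x)$. By connectedness so would $\Sigma$, contrary to its
diameter being $2$. Hence $S\cap B_{2r}(x)$ lies within $cr/K$ of a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{round}]
Suppose the conclusion fails for flows $f_j$ with $\epsilon_j$-round initial images,
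$\epsilon_j\to0$. Normalise these images to contain $0$ and have diameter $2$. Roundness in $B_3(0)$
shows that, along a subsequence, they lie within $o(1)$ of a fixed $S$, which is a hyperplane or a
sphere of radius at least $1$.

Let $\delta>0$ be small. Take $\beta$ from Theorem \ref{life} and $\rho$ from Lemma \ref{flat}, and
put $t_\delta=(\beta\rho)^4\le\delta^4$. For large $j$, at time $t_\delta$ the hypersurface lies
within $c\delta t_\delta^{1/4}$ of $S$ and has $|A|\le\delta t_\delta^{-1/4}$. By interpolation
along geodesics, the tangential gradient of the signed distance to $S$ is at most $c\delta$. The
nearest point projection to $S$ is thus a covering map with compact connected domain. So $S$ is a
sphere, and since $n\ge2$ the immersion $f_j(\cdot,t_\delta)$ parametrises a normal graph over $S$
with $C^1$ norm at most $c\delta$. In particular its isoperimetric ratio exceeds that of a sphere by
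at most $c\delta$.

Fix one such $\delta_0$, small enough for Lemma \ref{emb}, and let $t_0=t_{\delta_0}$. By Lemma
\ref{interior} the graphs at time $t_0$ subconverge smoothly. The isoperimetric ratio is
nonincreasing by \eqref{volarea}, and $\delta$ above is arbitrarily small. Hence the limit attains
equality in the isoperimetric inequality, and is a round sphere.

By \cite{EMS}, for large $j$ the flow $f_j$ is immortal, is embedded for $t\ge t_0$, and converges
as claimed. On a round sphere the ratio of chord to arc is at least $2/\pi$, so
$\omega(t_0)>\frac12$ for large $j$. Lemma \ref{emb} gives embeddedness on $[0,t_0]$, and this
contradicts the choice of $f_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Proposition \ref{static} and Theorem \ref{round}.

Let $n=2$ and $E(0)<\pi/3$. By Proposition \ref{mono} and Gauss--Bonnet,
$\frac14\int H^2d\mu\le4\pi+\frac12E<8\pi$ at all times, so every $f_t$ is an embedding \cite{LY}.
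By \eqref{volarea} and the isoperimetric inequality, the area is bounded away from zero.

Suppose $T<\infty$. Choose $t_j\nearrow T$ with $\kappa(t_j)=\max_{[0,t_j]}\kappa\to\infty$, and
rescale so that $t_j$ becomes time $0$ and $\kappa(0)=1$. The integral in Proposition \ref{mono} is
scale invariant, so $\int_{-1}^0\vn{A^o}_\infty^4dt\to0$ for the rescaled flows. Base them at points
where $\kappa(0)$ is attained. By Lemma \ref{interior} they subconverge on $[-\frac12,0]$, and at
time $0$ the limit is complete, umbilic and not flat. It is therefore a round sphere. Being compact,
it is the limit of the entire rescaled surfaces. Thus $|M_{t_j}|=O(\kappa(t_j)^{-2})\to0$, a
contradiction.

Hence $T=\infty$, and $\vn{A^o}_\infty\to0$ along a sequence of times. The area is bounded, so $E$
eventually falls below the constant of the first assertion, which completes the proof.
\end{proof}

\section{Blowup analysis}

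This section proves Theorem \ref{sing}. We join two slightly oblate spheres by a small catenoidal
neck. The lobes tend to become round, but their centres of mass cannot move apart to make room. As
long as the neck stays catenoidal the area must therefore decrease at a definite rate, and this can
only last for a finite time. The catenoid has one unstable mode, which we suppress by the choice of
one parameter.

We first describe the shape of the dumbbells and then control the unstable mode. Next we construct
the initial data and select the parameter. Embeddedness is proved last.

Notation is local to this section. We fix a small $\lambda>0$ and put
\[
\eta=\lambda^{2/3},\qquad\delta=\lambda\log(1/\lambda).
\]
The positive constants $c,C$ and the symbols $O(\cdot)$ and $o(\cdot)$ are uniform over all surfaces
considered, and $o(\cdot)$ refers to $\lambda\to0$.

A \emph{dumbbell} is an immersion of $S^2$ which is equivariant under rotations about the $z$-axis
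and under $z\mapsto-z$. We parametrise the upper half $(r,z)$ of its profile by $u\in[0,\infty)$,
where $du=ds/r$, the waist is $u=0$, and the pole is $u=\infty$. With
$\nu=(\sin\theta,-\cos\theta)$ and $'=\partial_u$,
\begin{equation}\label{ode}
r'=r\cos\theta,\qquad z'=q:=r\sin\theta,\qquad\theta'=rH-\sin\theta,\qquad q'=Hrr' ,
\end{equation}
and $(r,z,\theta)(0)=(m,0,\pi/2)$. The principal curvatures are $k_1=\theta'/r$ and
$k_2=\sin\theta/r$. On symmetric functions $\Delta=r^{-2}\partial_u^2$, and $d\mu=2\pi r^2du$.
Unmarked integrals and $L^2$ norms are taken over $[0,\infty)$ with respect to $du$. Set
\begin{gather*}
L=\log(4/m),\qquad w=e^{-|u-L|},\qquad\Gamma=\sup rw^{-1/2},\\
D=\int(H')^2,\qquad\epsilon=\sqrt D+\lambda .
\end{gather*}
We call a dumbbell \emph{admissible} if its volume is $8\pi/3$, its area is at most
$8\pi+C_0\lambda$, and
\begin{equation}\label{adm}
m<\sqrt\lambda,\qquad D<\delta,\qquad\Gamma<10 .
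\end{equation}
Here $C_0$ is the absolute constant produced in Lemma \ref{data}. Closing each half with a disc and
using the isoperimetric inequality for signed volume, we see that an admissible dumbbell has
\begin{equation}\label{arealow}
|M|\ge8\pi-2\pi m^2\ge8\pi-2\pi\lambda .
\end{equation}

\begin{lem}\label{shape}
An admissible dumbbell has the following properties.
\begin{enumerate}
\item[(a)] $|H-2|\le C\epsilon(1+|u-L|)^{1/2}$.
\item[(b)] $cw\le r\le4w$ and $|rH|+|\sin\theta-\sech u|\le Cw^{1/2}$. Moreover
$|r/(m\cosh u)-1|+|\cos\theta-\tanh u|\le Cw^{1/2}$ on $[0,L]$, and $1+\cos\theta\le Cw^{1/2}$ on
$[L,\infty)$.
\item[(c)] $(r,\sin\theta,\cos\theta)(L+v)=(\sech v,\sech v,-\tanh v)+o(1)$, locally uniformly in
$v$.
\item[(d)] $m\le C\epsilon$, and $p:=q-r^2$ satisfies
$p=(m-m^2)\mathbf 1_{[0,L]}+O(\epsilon w^{3/2})$.
\item[(e)] $\int_M|A^o|^2d\mu=8\pi+o(1)$.
\end{enumerate}
\end{lem}

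\begin{proof}
We have $\int_M\IP f\nu d\mu=8\pi$ and $\int_MH\IP f\nu d\mu=2|M|=16\pi+O(\lambda)$. Also
$|H-H(L)|\le\sqrt{D|u-L|}$, and $\Gamma<10$ gives $r^2\le100w$ and $|f|\le C$. It follows that
$|H(L)-2|\le C\epsilon$, which proves (a).

In the spinor variables $X=\sqrt r\cos\frac\theta2$ and $Y=\sqrt r\sin\frac\theta2$, the system
\eqref{ode} reads
\[
2X'=X-rHY,\qquad2Y'=-Y+rHX .
\]
On $[0,L]$ we have $X^2+Y^2=r\le me^u=4w$, and so $|rH|\le Cw^{1/2}$ by (a). Variation of constants
gives
\[
(X,Y)=\sqrt{m/2}\;e^{u/2}\big((1,e^{-u})+O(w^{1/2})\big).
\]
This proves (b) on the part of $[0,L]$ where $w$ is below a small constant. On the rest of $[0,L]$
the bound $r\ge cw$ follows from $|r'|\le r$, and the other claims are trivial.

Next, $p'=(H-2)rr'$ and $p(\infty)=0$, so $|p|\le C\epsilon$. Any limit of $(r,\theta)(L+\cdot)$ as
$\lambda\to0$ therefore satisfies $r=\sin\theta=\theta'$. By the previous paragraph it has
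$r\sim2e^v$ as $v\to-\infty$. This determines the limit and proves (c).

Near the pole let $\varphi=\theta-\theta(\infty)$. Then $\cos\theta=-\cos\varphi$ and
$\varphi'=\sin\varphi+rH$, where $|rH|\le Cw^{1/3}$ by (a) and $\Gamma<10$. Let $u\ge L+v_0$ with
$v_0$ large. On $[u,\infty)$ the function $|\varphi|$ cannot cross the level $2Cw(u)^{1/3}$
downwards. Since $\varphi\to0$, we get $|\varphi(u)|\le2Cw(u)^{1/3}$. Hence
$(\log(r/w))'=O(w^{2/3})$, which with (c) gives $cw\le r\le4w$ on $[L,\infty)$. Now
$|rH|\le Cw^{1/2}$, and repeating the argument gives $|\varphi|\le Cw^{1/2}$. This completes (b).

For (d), integrate $|p'|\le C\epsilon w^{3/2}$ from $0$ and from $\infty$, and compare the results
at $L$. Finally $\int_M|A^o|^2d\mu=2\pi\int(rH-2\sin\theta)^2$. By (a)--(c) and dominated
convergence $\vn{rH-2\sin\theta+2\sech u}_2=o(1)$, which gives (e).
\end{proof}

The height of the centre of mass of the upper half is $Z=\frac34\int zr^2q$. Note that
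$\frac34\int r^2q=1$.

\begin{lem}\label{centre}
An admissible dumbbell has $Z=1+mL+O(\epsilon)$. Along a flow of admissible dumbbells,
$\ddt Z\le C\epsilon\sqrt D$.
\end{lem}

\begin{proof}
The function $\zeta=z+\cos\theta$ satisfies $\zeta'=p+p^2/r^2-q(H-2)$. At $u=L/2$, where
$w=\sqrt m/2$, Lemma \ref{shape} gives $z=mL/2+O(\epsilon)$ and $\sin\theta=O(\sqrt m+\epsilon)$,
and so $\cos\theta=1+O(\epsilon)$. Integrating from there,
\[
\zeta=1+m\min\{u,L\}+O(\epsilon)\qquad(u\ge L/2).
\]
Since $\zeta$ is bounded, $r^2|q|\le Cw^3$ and $m\le C\epsilon$, we obtain
$\frac34\int\zeta r^2q=1+mL+O(\epsilon)$. The remaining contribution to $Z$ is a multiple of
$\int r^2q\cos\theta=-m^4/4+\int prr'=O(\epsilon)$.

Along the flow $\ddt Z=\frac32\int zH''=-\frac32\int(r^2+p)H'$. By \eqref{ode} and Lemma
\ref{shape},
\begin{gather*}
\int r^2H'=2m-m^2H(0)\ge m,\\
\Big|\int pH'\Big|\le(m\sqrt L+C\epsilon)\sqrt D\le m+mLD+C\epsilon\sqrt D .
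\end{gather*}
As $mL\le1$, the claim follows.
\end{proof}

We now isolate the unstable mode of the catenoid. Let $\cH$ be the space of functions on
$[0,\infty)$ with $\vn{V}_\cH^2=\int((V')^2+V^2\sech^2u)<\infty$, and let
\[
Q(V,W)=\int\big(V'W'-2VW\sech^2u\big).
\]

\begin{lem}\label{spectral}
There is an even $\Psi\in C_c^\infty(\R)$ with $\int(\Psi')^2=1$ such that, with
$\psi=\Psi''\sech^2u$ and $\ell(V)=\int V\Psi\cosh^2u$,
\begin{equation}\label{coercive}
Q(V,V)+K\ell(V)Q(V,\psi)\ge c\vn{V}_\cH^2\qquad(V\in\cH,\ K\in\{2,3\}).
\end{equation}
\end{lem}

\begin{proof}
In the variable $x=\tanh u$ we have $Q(V,V)=\int_0^1((1-x^2)V_x^2-2V^2)dx$. The even Legendre
polynomials diagonalise this form, with eigenvalues $-2,4,18,\dots$. So $Q$ is a nondegenerate
Lorentzian form on $\cH$. It is therefore coercive on the $Q$-orthogonal complement of any $\psi$
with $Q(\psi,\psi)<0$.

Put $GV(u)=\int_0^uV\cosh^2v\,dv$, and minimise $Q(\psi,\psi)$ over $\psi\in\cH$ with
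$\vn{G\psi}_2\le1$. Such a $\psi$ is $O(\sqrt u)$ at infinity, so
$\liminf_{u\to\infty}|\psi\,G\psi|=0$. Integration by parts then gives
$\int\psi^2\cosh^2u\le\vn{\psi'}_2$. Thus minimising sequences are bounded in $\cH$, and the minimum
$-\Lambda$ is attained at some $\psi$.

The compactly supported $V$ with $\int V\cosh^2u=0$ are dense in $\cH$, because this linear
condition is not continuous. Since $Q(1,1)<0$, it follows that $\Lambda>0$ and $\vn{G\psi}_2=1$. For
these $V$ the Euler--Lagrange equation is
\[
Q(V,\psi)=-\Lambda\int G\psi\,GV=\Lambda\int V\Psi\cosh^2u,\qquad\text{where }\Psi'=G\psi .
\]
Choose the additive constant in $\Psi$ so that the outer terms agree for all compactly supported
$V$. Then $\Phi=\psi+i\sqrt\Lambda\,\Psi$ satisfies
\[
\Phi''=i\sqrt\Lambda\,\Phi\cosh^2u-2\psi\sech^2u,\qquad\Phi'(0)=0,
\]
and so extends to a smooth even function. For large $u$ the quantity
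$h=-\operatorname{Re}((1-i)\overline\Phi\Phi')$ obeys
\[
-h'\ge c\big(|\Phi'|^2+|\Phi|^2\cosh^2u\big)\ge c|h|\cosh u .
\]
Since $\Phi'\in L^2$, we have $\liminf|h|=0$ as before. So $h$ is eventually nonnegative and decays
faster than any exponential. The same then holds for $\int_u^\infty(|\Phi'|^2+|\Phi|^2\cosh^2v)dv$.

In particular $\ell$ is bounded on $\cH$, $Q(\cdot,\psi)=\Lambda\ell$, and $\ell(\psi)=-1$. The
function $W=V+\ell(V)\psi$ is $Q$-orthogonal to $\psi$, and the left side of \eqref{coercive} equals
$Q(W,W)+(K-1)\Lambda\ell(V)^2$. This is coercive. Cutting off $\Psi$ far out and renormalising
changes $\psi$ in $\cH$, and $\ell$ in $\cH^*$, by arbitrarily little, so \eqref{coercive} persists.
\end{proof}

From now on $V=\Delta H$. Define
\[
a=\int H\Psi''=-\int H'\Psi'=\int r^2V\Psi,\qquad N^2=\vn{V}_\cH^2+\int wV^2 ,
\]
and note that $a^2\le D$. The point of the next estimate is that its constants do not depend on $m$.

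\begin{prop}\label{cone}
Along a flow of admissible dumbbells,
\[
\ddt(D-Ka^2)+cN^2\le CD\qquad(K\in\{2,3\}).
\]
\end{prop}

\begin{proof}
Let $P=r^2|A|^2$. From $\partial_tg=2VA$ and $\partial_tH=-r^{-2}(V''+PV)$ we compute
\[
\ddt D=-2\int\big((V')^2-PV^2\big)-\int(k_1-k_2)V(H')^2 .
\]
We have $H''=r^2V$, and $H'$ vanishes at $0$ and at $\infty$. Integrating from $0$ if $u\le L$, and
from $\infty$ otherwise, gives $|H'|\le Cw^{3/2}N$. As $|A|\le C/w$, the last integral is at most
$C\sqrt DN^2$ in absolute value. By Lemma \ref{shape}(b), for any $\alpha>0$ we have
$|P-2\sech^2u|\le\alpha\sech^2u+C_\alpha w$. Hence
\begin{equation}\label{Ddot}
\ddt D\le-2Q(V,V)+(2\alpha+o(1))N^2+C_\alpha\int wV^2 .
\end{equation}

The coordinate $u$ of a point moving normally changes at the rate $b(u)=\int_0^u(k_1-k_2)V\,dv$. On
the support of $\Psi$ we have $|b|\le CN/m$, and $m^2r^{-2}=\sech^2u+O(\sqrt m)$ in $C^1$, and
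$P=2\sech^2u+O(\sqrt m)$. Using $V'(0)=0$ we obtain
\begin{align*}
m^2\ddt a&=-\int(V''+PV)\frac{m^2}{r^2}\Psi''-m^2\int bH'\Psi''=Q(V,\psi)+O(\sqrt mN),\\
m^{-2}a&=\ell(V)+O(\sqrt mN).
\end{align*}
So $\ddt a^2=2\ell(V)Q(V,\psi)+o(1)N^2$. Combining this with \eqref{Ddot} and \eqref{coercive}, and
fixing $\alpha$ small, gives
\[
\ddt(D-Ka^2)\le-cN^2+C\int wV^2 .
\]
To absorb the last term, use $w\le\gamma w^{1/2}+\gamma^{-2}w^2$ with $\gamma$ small, together with
\[
\int w^{1/2}V^2\le CN^2,\qquad\int w^2V^2\le C\int r^2V^2=-C\int H'V'\le C\sqrt DN .
\]
The first of these holds because $|V(u)|\le CN(1+|u-L|)^{1/2}$.
\end{proof}

We next construct the initial data. The neck lowers $\int|A^o|^2d\mu$ by a multiple of $\lambda$,
while flattening the lobes costs only $O(\eta^2)$.

\begin{lem}\label{data}
There is a smooth family of embedded admissible dumbbells, indexed by
$|\sigma|\le\frac12\sqrt\delta$, with $H=2+o(1)$ uniformly and
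\begin{gather*}
D=\sigma^2+o(\delta),\qquad a=-\sigma+o(\sqrt\delta),\qquad Z\le1-\eta/2,\\
\int_M|A^o|^2d\mu=8\pi(1-\lambda)+o(\lambda).
\end{gather*}
\end{lem}

\begin{proof}
Let $\Sigma$ be the convex surface of revolution on which $q=q_0(r):=r^2+\eta r^4$. On it
$r=\sin\theta-\eta\sin^3\theta+O(\eta^2)$ for $0\le\theta\le\pi$, and $dz=\tan\theta\,dr$. Up to
errors $O(\eta^2)$, its half height, volume and area are therefore
\begin{equation}\label{oblate}
1-2\eta,\qquad\tfrac{4\pi}3(1-4\eta),\qquad4\pi\big(1-\tfrac83\eta\big).
\end{equation}
Fix a smooth $\chi$ with $\chi=1$ on $[0,\frac14]$ and support in $[0,\frac12)$. Replace the lower
cap $\{r\le\frac12\}$ of $\Sigma$ by the graph over $\lambda\le r\le\frac12$ determined by
\[
q=q_0(r)+\chi(r)\Big(\lambda-q_0(\lambda)
+\sigma\int_\lambda^r\Psi\big(\arcosh(\rho/\lambda)\big)\rho\,d\rho\Big).
\]
Here $0<q<r$ for $r>\lambda$, and $r-q$ has a simple zero at $r=\lambda$. Placing this circle at
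$z=0$ and reflecting gives a smooth embedded dumbbell. On the new cap
\begin{equation}\label{Hinit}
H=q_r/r=2+4\eta r^2+\sigma\Psi\big(\arcosh(r/\lambda)\big)+\lambda_1\chi_r/r,
\end{equation}
with a constant $\lambda_1=O(\lambda)$. So $H=2+o(1)$. Writing
$q=r^2+\lambda-\lambda^2+\int_\lambda^r(H-2)\rho\,d\rho$, we find
\begin{equation}\label{rinit}
(r')^2=r^2-q^2=(r^2-\lambda^2)\big((1-\lambda)^2-r^2+o(1)r\big).
\end{equation}

Thus $r/\lambda\to\cosh u$ in $C^1$ on compact intervals. By \eqref{Hinit},
$\vn{H'-\sigma\Psi'}_2\le C\eta+o(1)|\sigma|=o(\sqrt\delta)$, which gives the claims on $D$ and $a$.
Integrating \eqref{rinit} shows that $r$ reaches $\frac12$ at $u=L-\arcosh2+o(1)$. From there on the
profile is that of $\Sigma$, so $r=(1+o(1))\sech(u-L)$. Together with $r\le\lambda e^u$ this gives
$\Gamma\le4$.

Outside the neck $\{r\le\frac14\}$ of the new caps we have $|A^o|\le C\eta$. On the neck
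$|A^o|^2=2F^2/r^4$, where
\[
F=q-\tfrac12Hr^2=\lambda-\lambda^2+o(\lambda^2)-\eta r^4 .
\]
We use \eqref{rinit}, the relation $\eta^2=o(\lambda)$, and
\[
\int_\lambda^\infty\frac{\lambda^2\,dr}{r^2\sqrt{r^2-\lambda^2}}=1,\qquad
\int_\lambda^\infty\frac{\lambda^2\,dr}{r\sqrt{r^2-\lambda^2}}=\frac{\pi\lambda}2,
\]
to obtain
\begin{align*}
\int_M|A^o|^2d\mu
&=8\pi\int_\lambda^{1/4}\frac{F^2\big(1+\lambda+O(r^2)+o(1)r\big)}{r^2\sqrt{r^2-\lambda^2}}\,dr
+O(\eta^2)\\
&=8\pi(1-2\lambda+\lambda)+o(\lambda).
\end{align*}

The modification changes $\sin\theta$ by $O(\lambda/r)$. So it changes the area and volume of
$\Sigma$ by $O(\lambda)$, and heights by $O(\lambda\log(1/\lambda))=o(\eta)$. Finally we dilate by
the factor $1+\frac43\eta+O(\lambda)$ which makes the volume $8\pi/3$. By \eqref{oblate} the area
becomes at most $8\pi+C_0\lambda$, and $Z=1-\frac23\eta+o(\eta)$. The dilation changes $m$, $H$,
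$D$, $a$ and $\Gamma$ only by factors $1+o(1)$.
\end{proof}

\begin{prop}\label{shoot}
For some $\sigma$, the flow starting from the dumbbell of Lemma \ref{data} is admissible on all of
$[0,T)$ and has $T<\infty$. Its waist satisfies $|m(t)-m(s)|\le|t-s|^{1/2}$, and $m(t)\to0$ as
$t\nearrow T$.
\end{prop}

\begin{proof}
The symmetries are preserved, by uniqueness. The quantities in \eqref{adm} are continuous in
$(t,\sigma)$; for $\Gamma$, note that $re^u$ is bounded locally uniformly in $(t,\sigma)$. Let
$[0,T_\sigma)$ be the largest interval on which the flow exists and \eqref{adm} holds. By
\eqref{volarea} the flow is admissible there, and with \eqref{arealow} we get
\begin{equation}\label{diss}
\int_0^{T_\sigma}D\,dt\le C\lambda=o(\delta).
\end{equation}
As long as $Z\le1-\eta/3$, Lemma \ref{centre} gives $mL+\eta/3\le C\epsilon$. Then
$\sqrt D\ge c\eta\ge\lambda$, and so $\ddt Z\le CD$ and $Z\le1-\eta/2+C\lambda$. By continuity these
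estimates hold on all of $[0,T_\sigma)$. Since $L\ge\frac12\log(1/\lambda)$, on this interval we
have
\begin{equation}\label{improved}
D\ge c\eta^2,\qquad m\le C\sqrt\delta/L\le\tfrac12\sqrt\lambda,\qquad\Gamma\le4,
\end{equation}
the last by Lemma \ref{shape}(b). In particular $T_\sigma<\infty$, by \eqref{diss}.

By Proposition \ref{cone} and \eqref{diss}, neither $D-2a^2$ nor $D-3a^2$ can increase by more than
$o(\delta)$ over a subinterval of $[0,T_\sigma)$. Let $U_\pm$ be the set of $\sigma$ such that, at
some time $t<T_\sigma$,
\[
D-3a^2<-\delta/4\qquad\text{and}\qquad\pm a>0 .
\]
These sets are relatively open, and $\mp\frac12\sqrt\delta\in U_\pm$ by Lemma \ref{data}. They are
disjoint: after such a time $D-3a^2$ stays negative, so $a$ cannot vanish. Hence some $\sigma$ lies
in neither set. For this $\sigma$,
\[
D=3(D-2a^2)-2(D-3a^2)\le o(\delta)+\delta/2\qquad\text{on }[0,T_\sigma).
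\]
With \eqref{improved}, all three inequalities in \eqref{adm} hold with a margin. So $T_\sigma=T$.

Proposition \ref{cone} also gives $\int_0^TN^2dt\le C\delta$. Since $|\ddt m|=|V(0)|\le CN$, the
H\"older estimate follows, and $m$ has a limit at $T$. A ball of radius $\rho$ meets a parallel
circle of radius $r$ in an angle at most $C(\rho/r)^{1/2}$. Lemma \ref{shape}(b) and
$w\ge me^{-u}/4$ therefore give
\[
\int_{f^{-1}(B_\rho(x))}|A|^2d\mu\le C\rho^{1/2}\int(\sech^2u+w)w^{-1/2}\le C(\rho/m)^{1/2}.
\]
The Lifespan Theorem of \cite{W12} states that if the left side is below an absolute constant for
all $x$, then the flow exists for a further time $c\rho^4$. Hence $T-t\ge cm(t)^4$, and $m\to0$.
\end{proof}

It remains to show that the two halves do not meet. Lemma \ref{shape}(a) does not determine the sign
of $H$ at very small radii. We recover it from an almost monotone quantity.

\begin{prop}\label{embedded}
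The flow of Proposition \ref{shoot} is embedded for all $t<T$.
\end{prop}

\begin{proof}
By Lemma \ref{shape}(b),(c), and since $\theta'<0$ on $[0,1]$, the radius $r$ is strictly increasing
on $[0,L-1]$ and strictly decreasing on $[L+1,\infty)$. Also $z'>0$ on $[L-2,L+2]$, and
$z=1+\tanh(u-L)+o(1)$ uniformly. So the upper profile is a simple curve. It suffices to show that
$q>0$ on the sheet $m\le r\le\frac12$ adjacent to the waist, for then $z>0$ whenever $u>0$. All
integrals below are taken over this sheet, on which
\[
1-\cos\theta\le\sin^2\theta,\qquad|\sin\theta|\le C(m/r+r^{1/2}).
\]

Let $\Delta_0$ be the Laplacian of $\R^2$. For a smooth radial function $\xi$ on $\R^2$ supported in
$\{r<\frac12\}$ put
\[
I[\xi]=\int z\,\Delta_0\xi\,r\,dr=-\int q\,r\xi_r\,du .
\]
Suppose that $m\le2R^2\le1$, and that the $j$-th derivatives of $\xi$ are bounded by
$CR^{-j}(1+r/R)^{-10}$ for $j\le4$. We claim that, with $\xi$ independent of time,
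\begin{align}
I[\xi]&=m\xi(0)+\int H\xi\,r\,dr+O(R^{5/2}),\label{I1}\\
\ddt I[\xi]&=-\int H\Delta_0^2\xi\,r\,dr+O(R^{-1}).\label{I2}
\end{align}
To see this let $J=(r/R)^2(1+r/R)^{-10}$, so that $|r\xi_r|+R^2|r(\Delta_0\xi)_r|\le CJ$. Inserting
a factor $\cos\theta$ in the second expression for $I[\xi]$ gives
$-\int q\xi_rdr=m\xi(m)+\int H\xi\,r\,dr$. The error made is at most
\[
C\int r|\sin\theta|^3J\,du\le C\int(m^2/r+r^{5/2})J\,du\le CR^{5/2},
\]
and $m|\xi(m)-\xi(0)|\le CR^4$. This is \eqref{I1}.

Next, $2\pi I[\xi]$ is the signed integral of $\Delta_0\xi$ over the region between the sheet and
$\{z=0\}$. Hence
\[
\ddt I[\xi]=-\int H''\Delta_0\xi\,du=\int H'\,r(\Delta_0\xi)_r\cos\theta\,du .
\]
Dropping the factor $\cos\theta$ costs at most $C\sqrt DR^{-2}\vn{(m/r+r)J}_2\le CR^{-1}$.
Integration by parts then gives \eqref{I2}, since the boundary term is at most
$C|H(0)|m^2R^{-4}\le Cm^{3/2}R^{-4}\le CR^{-1}$.

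Let $k(r,\tau)=\tau^{-1/2}k(r\tau^{-1/4},1)$ be the fundamental solution of
$\partial_\tau+\Delta_0^2$, normalised by $\int_0^\infty k\,r\,dr=1$. It is a Schwartz function in
space. Its Fourier transform is positive, so $k(0,1)>0$. Let $\rho_0$ be a small constant,
independent of $\lambda$. Given $t_1<T$ and $\sqrt{m(t_1)}\le\rho\le\rho_0$, set
\[
t_0=\max\{0,t_1-\rho_0^4\},\qquad R=(t_1-t+\rho^4)^{1/4},\qquad\phi=\chi(r)k(r,R^4)
\]
for $t\in[t_0,t_1]$. Proposition \ref{shoot} gives $m(t)\le2R^2$. The function
$\partial_t\phi-\Delta_0^2\phi$ is bounded and supported in $\{\frac14\le r\le\frac12\}$, and
$\partial_t\phi(0,t)>0$. Applying \eqref{I2} to $R^2\phi$ and \eqref{I1} to $R^6\partial_t\phi$, at
each fixed time, we find
\[
\ddt\big(I[\phi]\big)=m\,\partial_t\phi(0,t)+O(R^{-7/2})\ge-CR^{-7/2}.
\]
So $I[\phi]$ decreases by at most $C\rho_0^{1/2}$ on $[t_0,t_1]$.

At time $t_0$, \eqref{I1} gives $I[\phi]\ge2-C\rho_0^{1/2}-o(1)$. Here we use Lemma \ref{data} if
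$t_0=0$, and Lemma \ref{shape}(a) with $R\ge\rho_0$ otherwise. At time $t_1$ we regard $H$ as a
function of $r$. For any two radii on the sheet,
\begin{equation}\label{osc}
|H(r_1)-H(r_2)|\le C\sqrt D\,\big(1+|\log(r_1/r_2)|\big)^{1/2}.
\end{equation}
Therefore \eqref{I1} gives
\[
I[\phi]\le Cm/\rho^2+(1+O(\rho_0))H(\rho)+C\rho_0^{1/2}+o(1).
\]
Choose $\rho_0$ small, $C_1$ large, and then $\lambda$ small. We conclude that $H\ge1$ for
$C_1\sqrt m\le r\le\rho_0$. By Lemma \ref{shape}(a) the same holds for $r\ge\rho_0$. For
$r\le C_1\sqrt m$ we use \eqref{osc} with $r_2=C_1\sqrt m$. Altogether,
\[
q(r)=m+\int_m^rH(\rho)\rho\,d\rho\ge m-C\sqrt D\,m>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
Fix $\lambda$ sufficiently small and take the flow of Proposition \ref{shoot}. It has $T<\infty$ and
$m(t)\le(T-t)^{1/2}$, and it is embedded by Proposition \ref{embedded}. The integral
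$\int|A^o|^2d\mu$ is initially below $8\pi$ by Lemma \ref{data}, and stays below $9\pi$ by Lemma
\ref{shape}(e).

As $t\nearrow T$ we have $w\to0$ on compact intervals of $u$. By Lemma \ref{shape}(b) and
\eqref{ode}, $(r,z)/m\to(\cosh u,u)$ locally in $C^2$. The rest of the rescaled surface leaves every
compact set, since $r\ge cme^u$ on $[0,L]$ and $z\ge\frac12$ on $[L,\infty)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95}
(1972), 417--491.

\bibitem{BCL} D.~Bakry, D.~Concordet and M.~Ledoux, \emph{Optimal heat kernel bounds under
logarithmic Sobolev inequalities}, ESAIM Probab. Statist. \textbf{1} (1997), 391--407.

\bibitem{Bl} S.~Blatt, \emph{A singular example for the Willmore flow}, Analysis \textbf{29} (2009),
407--430.

\bibitem{Br} S.~Brendle, \emph{The logarithmic Sobolev inequality for a submanifold in Euclidean
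space}, Comm. Pure Appl. Math. \textbf{75} (2022), 449--454.

\bibitem{CL} S.-S. Chern and R.~K. Lashof, \emph{On the total curvature of immersed manifolds},
Amer. J. Math. \textbf{79} (1957), 306--318.

\bibitem{EMS} J.~Escher, U.~F. Mayer and G.~Simonett, \emph{The surface diffusion flow for immersed
hypersurfaces}, SIAM J. Math. Anal. \textbf{29} (1998), 1419--1433.

\bibitem{He} O.~Hershkovits, \emph{Mean curvature flow of Reifenberg sets}, Geom. Topol. \textbf{21}
(2017), 441--484.

\bibitem{KL} H.~Koch and T.~Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math.
\textbf{16} (2012), 209--235.

\bibitem{KS01} E.~Kuwert and R.~Sch\"atzle, \emph{The Willmore flow with small initial energy},
J. Differential Geom. \textbf{57} (2001), 409--441.

\bibitem{KS02} E.~Kuwert and R.~Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm.
Anal. Geom. \textbf{10} (2002), 307--339.

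\bibitem{KS04} E.~Kuwert and R.~Sch\"atzle, \emph{Removability of point singularities of Willmore
surfaces}, Ann. of Math. \textbf{160} (2004), 315--357.

\bibitem{LS} J.~LeCrone and G.~Simonett, \emph{On quasilinear parabolic equations and continuous
maximal regularity}, Evol. Equ. Control Theory \textbf{9} (2020), 61--86.

\bibitem{LY} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the
Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982),
269--291.

\bibitem{MPWW} J.~McCoy, S.~Parkins, G.~Wheeler and V.~Wheeler, \emph{Concentration-compactness for
the geometric polyharmonic heat flow}, arXiv:2608.20950.

\bibitem{MS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized
submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{Mu} W.~W. Mullins, \emph{Theory of thermal grooving}, J. Appl. Phys. \textbf{28} (1957),
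333--339.

\bibitem{Sc} R.~Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear
heat equation}, J. Funct. Anal. \textbf{263} (2012), 3922--3983.

\bibitem{SX} K.~Shiohama and H.~Xu, \emph{Rigidity and sphere theorems for submanifolds II}, Kyushu
J. Math. \textbf{54} (2000), 103--109.

\bibitem{W12} G.~Wheeler, \emph{Surface diffusion flow near spheres}, Calc. Var. Partial
Differential Equations \textbf{44} (2012), 131--151.

\bibitem{W26} G.~Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882, version of
20 November 2026.

\end{thebibliography}

\end{document}
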